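# Real-valued blow-up for the defocusing wave equation in the full Euler range

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct real radial solutions of $-\partial_t^2u+\Delta u=u^p$ on $\mathbb R^{1+d}$ that blow up in finite time from $C_c^\infty$ data, for $p=3$, $d\ge6$; for $p=5$, $d\ge5$; and for every odd $p\ge7$, $d\ge4$. These are all energy-supercritical pairs with $p$ odd and $d\ge4$, except $(d,p)=(4,5)$ and $(5,3)$. The proof uses no computer assistance.

## 1. Introduction

Consider
$$\Box u:=-\partial_t^2u+\Delta u=u^p,\qquad x\in\mathbb R^d,\quad p\ge3\text{ odd}.\tag{1.1}$$
The equation is energy-supercritical when $p>1+4/(d-2)$.

**Previous results.** Tao [T] proved blow-up for certain defocusing wave systems. Merle, Raphaël, Rodnianski and Szeftel [M1, M2] proved it for the defocusing Schrödinger equation, using imploding Euler flows. Using relativistic Euler flows, Shao, Wei and Zhang [S1, S2] obtained *complex-valued* blow-up for $\Box u=|u|^{p-1}u$ when $d=4$, $p\ge29$ or $d\ge5$, $p\ge17$. Buckmaster and Chen [BC] added $(d,p)=(4,7)$ with computer assistance.

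For *real-valued* solutions there are two results. Cadiot, Ionescu and Palasek [CIP] give a computer-assisted proof for $p=3,5,7$ in high dimensions. Shao, Wei and Zhang [S3] treat $d\ge4$ and $p\ge p_0$, for an unspecified large $p_0$.

| odd power | previously known | this paper |
|---|---|---|
| $p=3$ | $d\ge9$ [CIP] | $d\ge6$ |
| $p=5$ | $d\ge7$ [CIP] | $d\ge5$ |
| $p=7$ | $d\ge6$ [CIP] | $d\ge4$ |
| $9\le p<p_0$ | no dimension | $d\ge4$ |
| $p\ge p_0$ | $d\ge4$ [S3] | $d\ge4$ |

**Notation.** Put
$$k=d-1,\qquad \ell=1+\frac4{p-1},\qquad c=\ell^{-1/2},\qquad \beta_*=\frac{k}{\ell+\sqrt\ell}.$$
The last column of the table is exactly the condition $\beta_*>1$. We place the singularity at the origin and write
$$T=-t,\qquad r=|x|,\qquad Z=r/T,\qquad K(T_0)=\{|x|<T<T_0\}.$$
Let $f$ solve $f''+f^p=0$, $f(0)=1$, $f'(0)=0$, with minimal period $2L$. It is even, and $f(s+L)=-f(s)$.

A *profile with exponent $\beta$* is an odd real-analytic function $v:[-1,1]\to(-1,1)$ that solves
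$$Z\big[(1-Zv)^2-\ell(v-Z)^2\big]v'=(1-v^2)\big[\beta\ell(1-v^2)Z-kv(1-Zv)\big]\tag{1.2}$$
and for which $b=(Z-v)/(1-Zv)$ has positive derivative on $[-1,1]$. If $\beta>1$, set
$$\sigma=\frac{T^{1-\beta}}{\beta-1}\exp\Big((\beta-1)\int_0^Z\frac{v(a)\,da}{1-av(a)}\Big),\qquad \rho=(\sigma_t^2-\sigma_r^2)^{\frac1{p-1}}.$$
Then $\sigma_r=v\sigma_t$ and $\rho(t,0)=T^{-2\beta/(p-1)}$. Equation (1.2) is the relativistic Euler equation $\partial^\mu(\rho^2\partial_\mu\sigma)=0$; see [S2, §A.1] or [S3, §2.1].

**Theorem 1.** *Let $p=3$ and $d\ge6$, or $p=5$ and $d\ge5$, or $p\ge7$ be odd and $d\ge4$. There are infinitely many $\beta\in(1,\beta_*)$, accumulating at $\beta_*$, with the following property. For some $T_*>0$ and some real radial $C_c^\infty$ data at $t=-T_*$, the solution of (1.1) is smooth on $[-T_*,0)\times\mathbb R^d$, is bounded on $\{|x|\ge\epsilon\}$ for every $\epsilon>0$, and satisfies*
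$$\limsup_{t\uparrow0}|t|^{\frac{2\beta}{p-1}}u(t,0)=1,\qquad \liminf_{t\uparrow0}|t|^{\frac{2\beta}{p-1}}u(t,0)=-1.$$

Every profile has $\beta<\beta_*$ [S1, Lemma 2.1], so this is the whole range accessible through radial self-similar Euler implosion. We do not settle $d=3$ or $(d,p)=(4,5),(5,3)$.

Theorem 1 follows from two independent results.

**Theorem 2.** *Let $k\ge3$ be an integer and $\ell>1$ be real, with $k$ odd or $k\ge2\ell$. Then profiles exist for a sequence of exponents $\beta_n\uparrow\beta_*$.*

**Theorem 3.** *Let $d\ge4$, let $p\ge3$ be odd, and let $v$ be any profile with exponent $\beta>1$. For some $T_*>0$, (1.1) has a real radial solution, smooth on $\overline{K(T_*)}\setminus\{0\}$, with $u=\rho\,\big(f(\sigma)+O(\sigma^{-1/2})\big)$.*

Theorem 3 removes the analytic-radius hypothesis (Assumption 2) from [S3, Theorem 1.1]. That hypothesis is verified in [S3] only for large $p$.

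*Proof of Theorem 1.* Theorem 2 applies, since $\ell\le2$ if $k=4$, and $\ell\le3$ always. Take $\beta_n>1$ and apply Theorem 3. Extend the data at $t=-T_*$ to radial $C_c^\infty$ functions. By finite speed of propagation, the resulting solution agrees with the given one in the cone for as long as it exists.

As in [CIP], energy conservation and the radial Sobolev inequality give $|u|\lesssim|x|^{-(d-2)/2}$. Hence $u$ stays bounded up to any negative time. By the $L^\infty$ continuation criterion [So], it exists on $[-T_*,0)$. The two limits follow from Theorem 3. ∎

**Method and credit.** For Theorem 2 we let $\beta\to\beta_*$, where a node and a saddle of the profile equation merge. This limit is also used in [M2, BC], where the needed non-degeneracy is checked numerically. We replace that check by a monodromy argument and the Blaschke condition. The complex time in Lemma 6 comes from the theory of unfolded saddle-nodes [RT].

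For Theorem 3, the ansatz, the coordinates $(\sigma,X)$ and the first phase correction come from [S3], and the expansion to infinite order is modelled on [S2]. The obstacle is parametric resonance: the potential $pf(\sigma)^{p-1}$ can amplify perturbations exponentially in $\sigma$. We therefore do not solve a Cauchy problem. We prove a Carleman estimate *across* the fluid lines, where the periodic potential enters only through a fixed self-adjoint Hill operator. A Nash–Moser iteration then gives a smooth solution.

## 2. Proof of Theorem 2

Auxiliary notation in this section is local. Throughout, $0\le\beta<\beta_*$. We use the classical Briot–Bouquet theorem [H].

> **(BB)** Let $\Phi$ be holomorphic near $(0,w^0)$ with $\Phi(0,w^0)=0$, and call $a=\Phi_w(0,w^0)$ the exponent. If $a$ is not a positive integer, then $\zeta w'=\Phi(\zeta,w)$ has a unique holomorphic solution with $w(0)=w^0$. It depends holomorphically on parameters. If $a<0$, no other solution tends to $w^0$ as $\zeta\to0$ along the real axis.

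### 2.1. Two trajectories

In terms of $b$, equation (1.2) reads, for $0<Z<1$,
$$(1-Z^2)(1-\ell b^2)\,b'=b(1-b^2)\Big(G(b)-\frac kZ\Big),\qquad G(b)=\frac{k+1-\beta\ell}{b}+\ell(\beta-1)b.\tag{2.1}$$
The function $G$ is strictly convex on $(0,1]$, with $G(0+)=\infty$ and $G(1)=k+1-\ell<k$. So for $0<Z\le1$ the equation $G(b)=k/Z$ has exactly one root $\nu(Z)\in(0,1)$. Moreover $G'(\nu)<0$, $\nu'>0$, and $G(b)-k/Z$ has the sign of $\nu(Z)-b$.

The *sonic point*, where $b=\nu=c$, is
$$Z_s=\frac{kc}{k-\beta(\ell-1)}\in[c,1),\qquad v_s=\frac{\beta\sqrt\ell}{k-\beta\ell}\in[0,1).$$
Note that $Z_s\to1$ as $\beta\to\beta_*$. Let $\mu(Z)=(Z-v_s)/(1-Zv_s)$, so that $b=\mu$ means $v=v_s$. We have two barriers.

* On $b=\nu(Z)$, $Z\ne Z_s$, we have $(b-\nu)'=-\nu'<0$.
* Let $\beta>0$. On $v=v_s$, the right side of (1.2) has the sign of $Z-Z_s$, and the coefficient of $v'$ has the sign of $1-\ell b^2$. Thus $v'<0$ there, both when $Z<Z_s$, $0<b<c$ and when $Z>Z_s$, $b>c$. If $\beta=0$, then $v\equiv v_s=0$ is a solution.

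At $(Z,b)=(0,0)$ the exponent is $-k$. Hence (BB) gives an odd analytic solution $b_0$, with $b_0'(0)=\frac{k}{k+1}\nu'(0)>0$. By the barriers it continues to $(0,Z_s)$, with $\mu\le b_0<\nu$ and $b_0'>0$.

At $(1,\nu(1))$ the exponent is a negative number $-e$. Hence (BB) gives an analytic solution $b_1$, with $b_1'(1)=\frac e{1+e}\nu'(1)$. By the barriers it continues leftwards to $(Z_s,1)$, with $\nu<b_1<\mu$.

### 2.2. The sonic point

Substitute $b=c+(Z-Z_s)w$ in (2.1). This gives
$$(1-Z)(Z-Z_s)w'=h:=\frac{b(1-b^2)}{\ell(b+c)(1+Z)}\Big(\frac{k+1-\beta\ell}{bc}-\ell(\beta-1)-\frac{k}{ZZ_sw}\Big)-(1-Z)w.\tag{2.2}$$
With $\zeta=Z-Z_s$, this is $\zeta w'=\Phi(\zeta,w)$, where
$$\Phi(0,w)=-\frac{(w-w_-)(w-w_+)}{w},\qquad w_\pm=\mu'(Z_s)\lambda_\pm,\qquad \mu'(Z_s)=\frac{1-c^2}{1-Z_s^2}.$$
Here $\lambda_\pm$ are the roots of
$$Q(\lambda)=2\lambda^2-\big(k+2-\beta(\ell+1)\big)\lambda+\frac{(k-\beta\ell)^2-\beta^2\ell}{k}.$$
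We have
$$Q(0)=\frac{k(Z_s^{-2}-1)}{\ell-1}>0,\qquad Q(1)=-\beta(\ell-1)\Big(1-\frac{\beta\ell}{k}\Big),$$
and at $\beta=0$ the roots are $1$ and $k/2$. Hence $0<\lambda_-\le1<\lambda_+$. Put $R=\lambda_+/\lambda_-$. The exponent at $(0,w_-)$ is $a=R-1>0$, and
$$\frac{(R+1)^2}{R}=\frac{k\,(k+2-\beta(\ell+1))^2}{2\,((k-\beta\ell)^2-\beta^2\ell)}.$$
It follows that
$$R(0)=\frac k2,\qquad \operatorname{sign}R'(0)=\operatorname{sign}(2\ell-k),\qquad R\asymp\frac1{1-Z_s}\ \text{ as }\beta\to\beta_*.\tag{2.3}$$

Let $w_0$ (for $\zeta<0$) and $w_1$ (for $\zeta>0$) correspond to $b_0$ and $b_1$. By §2.1, their limit points as $\zeta\to0$ lie in $[\nu'(Z_s),\mu'(Z_s)]\subset(0,w_+)$. On $(0,w_+)$, $\Phi(0,w)$ has the sign of $w-w_-$. Therefore both solutions tend to $w_-$.

Near $(0,w_-)$, the equation contracts as $\zeta$ moves radially towards $0$. Moving once around a circle changes $|w-w_-|+|\zeta|$ by a bounded factor. So a solution starting near this point continues to a sector of opening $4\pi$, where $w-w_-=O(|\zeta|^\delta)$ for some $\delta>0$. The difference $y$ of two such solutions satisfies $\zeta y'=(a+O(|\zeta|^\delta))y$. Hence
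$$y=\text{const}\cdot\zeta^a\big(1+O(|\zeta|^\delta)\big),\quad\text{with nonzero constant unless }y\equiv0.\tag{2.4}$$
These statements are uniform for complex $\beta$ near any point of $[0,\beta_*)$.

Continue $w_1$ through the upper half-plane to small $\zeta<0$, and call the result $\tilde w$. By (2.4),
$$\Delta(\beta)=\lim_{\zeta\uparrow0}|\zeta|^{-a}(\tilde w-w_0)$$
exists and is analytic in $\beta$. Define
$$\mathcal A=\{\beta\in[0,\beta_*):\operatorname{Im}\Delta(\beta)=0\}.$$
Applying (2.4) to $\tilde w$ and its conjugate shows that $\beta\in\mathcal A$ if and only if $\tilde w$ is real. In that case $w_1$ is holomorphic at $\zeta=0$, by reflection and boundedness.

**Lemma 4.** *Let $I\subset(0,\beta_*)\setminus\mathcal A$ be a compact interval such that $R(I)$ has length at least $3$. Then some $\beta\in I$ is the exponent of a profile.*

*Proof.* On $I$, the function $\arg\Delta$ is continuous and stays in $(0,\pi)$ or in $(-\pi,0)$. So $a-\pi^{-1}\arg\Delta$ is an odd integer at some $\beta\in I$. There $a\notin\mathbb Z$, and $e^{-i\pi a}\Delta$ is real and negative.

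Let $w_{\rm an}$ be the real holomorphic solution through $(0,w_-)$ given by (BB). By (2.4),
$$w_0-w_{\rm an}=\big(\Delta_0+o(1)\big)|\zeta|^a,\qquad w_1-w_{\rm an}=\big(\Delta_1+o(1)\big)\zeta^a,$$
with $\Delta_0,\Delta_1$ real. Thus $e^{-i\pi a}\Delta=\Delta_1-e^{-i\pi a}\Delta_0$, which forces $\Delta_0=0$ and $\Delta_1<0$.

So $b_0$ continues analytically through $Z_s$, with slope $w_->0$, to a solution $b>b_1$. Since $b\equiv1$ is a solution, $b$ continues to $(Z_s,1)$ with $b_1<b<1$ and $b'>0$. By (2.1), its limit at $Z=1$ is $\nu(1)$ or $1$. The last assertion of (BB) excludes $\nu(1)$.

With $\eta=\operatorname{artanh}Z$, equation (2.1) now gives
$$\frac{d}{d\eta}\operatorname{artanh}b=1+O\big((1-b)+(1-Z)\big).$$
Thus $1-b$ decays exponentially in $\eta$, and $\operatorname{artanh}v=\eta-\operatorname{artanh}b$ has a finite limit. At $(1,v(1))$, the coefficient of $v'$ in (1.2) is $(1-\ell)(1-v)^2\ne0$. Hence $v$ is analytic at $1$, and $b'(1)=\frac{1+v(1)}{1-v(1)}>0$. ∎

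### 2.3. The exceptional set is sparse

**Lemma 5.** *The set $\mathcal A$ has no accumulation point in $[0,\beta_*)$.*

*Proof.* Otherwise $\mathcal A=[0,\beta_*)$, by analyticity. Let $v$ correspond to $b_1$. It is then holomorphic at $Z_s$ for every $\beta$. By Cauchy's formula, its Taylor coefficients are analytic in $\beta$ near $0$.

In the variable $\xi=(\ell Z^2)^{-1}-1$, equation (1.2) becomes
$$\big(2\xi+O(v)\big)v_\xi=kv-\beta\sqrt\ell\,(1+\xi)^{-1/2}+O(v^2),\tag{2.5}$$
where the remainders are analytic functions divisible by $v$ and $v^2$ respectively. Write $v=\sum_jv_j(\beta)(\xi-\xi_s)^j$, where $\xi_s=\xi(Z_s)=O(\beta)$.

At $\beta=0$ we have $v>0$ for $\xi<0$. Also $v_0=v_1=0$, because $v_s=0$ and $\lambda_-=1$. Let $v_m(0)$ be the first nonzero coefficient. Then $m\ge2$ and $(-1)^mv_m(0)>0$, and (2.5) gives $2m=k$. This is a contradiction if $k$ is odd.

Let $k=2m\ge2\ell$, and compare coefficients of $(\xi-\xi_s)^m$ in (2.5) for small $\beta$. The factor multiplying $v_\xi$ vanishes at $\xi_s$, with derivative $2+O(\beta)$ along the solution. So $v_{m+1}$ does not appear. The coefficient of $v_m$ is $(2+O(\beta))(m-R)$, since variations of $v$ have exponent $a+1=R$. Apart from the source, the other terms are at least quadratic in $v_0,\dots,v_{m-1}=O(\beta)$. Therefore
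$$(2+O(\beta))(m-R)\,v_m=-\beta\sqrt\ell\binom{-1/2}{m}+O(\beta^2).$$
This gives $2R'(0)v_m(0)=\sqrt\ell\binom{-1/2}m$. Hence $R'(0)>0$, contradicting (2.3). ∎

**Lemma 6.** *We have $\sum_{\beta\in\mathcal A}1/R(\beta)<\infty$.*

*Proof.* Near $\beta_*$, use $\epsilon=1-Z_s$ as a holomorphic parameter. Introduce a complex time $s$ by
$$z:=1-Z=\frac{\epsilon}{1-e^{\epsilon s}}.$$
Then (2.2) becomes $dw/ds=h$, and
$$|z|\le C\max\big\{|\epsilon|,\ \operatorname{dist}(s,2\pi i\mathbb Z/\epsilon)^{-1}\big\}.\tag{2.6}$$
By the formula for $h$, there are $w_*,\alpha>0$ such that $h$ is holomorphic near $(z,w,\epsilon)=(0,w_*,0)$ and
$$h=\alpha(w-w_*)+O\big(|z|+|\epsilon|+|w-w_*|^2\big).$$
Fix a small $\delta>0$. Call a path in the $s$-plane *admissible* if $|z|\le\delta^2$ along it and its direction is always within $\pi/4$ of the negative real direction. For $|\epsilon|\le\delta^2$, the disc $|w-w_*|\le\delta$ is forward invariant along admissible paths.

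Fix $S$ large, and then let $|\epsilon|$ be small with $\operatorname{Re}\epsilon>0$. At $z=0$, the function $h$ has a zero $w_*+O(\epsilon)$, with exponent $-(\alpha+O(\epsilon))/\epsilon$. This is not a positive integer. So (BB) gives a solution holomorphic at $z=0$, which equals $w_1$ when $\epsilon$ is real.

Continue this solution along the ray $s=S+\tau e^{-i(\arg\epsilon)/2}$, from $\tau=+\infty$ (where $z\to0$) to $\tau=0$. Then continue it along each of the broken lines $S\to\pm iS\to-S$. These paths are admissible by (2.6). Let $M(\epsilon)$ be the difference of the two values at $-S$. Then $|M|\le2\delta$. Also $M$ is holomorphic, since the ray can be kept fixed under small changes of $\epsilon$.

Now let $\epsilon>0$. The strip $0<\operatorname{Im}s<\pi/\epsilon$ corresponds to the lower half $Z$-plane. Its upper edge corresponds to $(Z_s,1)$, and the half-line $s\le-S$ to an interval immediately left of $Z_s$. The paths
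$$\operatorname{Im}s=\max\{y,\ S-|\operatorname{Re}s|\},\qquad 0\le y\le\pi/\epsilon,$$
traversed leftwards, are all admissible. So $w_1$ continues over the region they sweep out, and likewise over its mirror image. The two values at $-S$ are therefore those of $\tilde w$ and its conjugate. Hence $M(\epsilon)=0$ if and only if $\beta\in\mathcal A$.

By Lemma 5, $M\not\equiv0$. As a function of $1/\epsilon$, it is bounded and holomorphic on a right half-plane. The Blaschke condition gives $\sum\epsilon<\infty$ over its real zeros. Now use (2.3). ∎

For large $n$, choose a compact interval $I_n$ with $R(I_n)=[4n,4n+3]$. These intervals are disjoint and tend to $\beta_*$. Since $\sum1/n=\infty$, Lemma 6 shows that infinitely many of them miss $\mathcal A$. Lemma 4 completes the proof of Theorem 2. ∎

## 3. An approximate solution

From now on, fix a profile with $\beta>1$, and write $\mathcal E(u)=\Box u-u^p$.

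### 3.1. The Hill operator

Let $H=-\partial_s^2-pf(s)^{p-1}$. Then $Hf'=0$ and $Hf=-(p-1)f^p$. Call $\phi$ *antiperiodic* if $\phi(s+L)=-\phi(s)$.

**Lemma 7.**

*(i) On smooth even antiperiodic functions, $H$ is invertible. On smooth odd antiperiodic functions, its range is the orthogonal complement of $f'$.*

*(ii) The spectrum of $H$ on $L^2(\mathbb R)$ misses an interval $(-E,0)$, $E>0$. The projection $\Pi=\mathbf 1_{(-\infty,0)}(H)$ has a kernel bounded by $Ce^{-|s-s'|/C}$.*

*Proof.* We use classical Floquet theory [E]. The periodic eigenvalues $\lambda_j$ and the antiperiodic eigenvalues $\mu_j$ satisfy
$$\lambda_0<\mu_1\le\mu_2<\lambda_1\le\lambda_2<\mu_3\le\cdots.$$
The spectrum on $L^2(\mathbb R)$ is $[\lambda_0,\mu_1]\cup[\mu_2,\lambda_1]\cup\cdots$. Eigenfunctions for $\mu_{2j-1}$ and $\mu_{2j}$ have $2j-1$ zeros in $[0,L)$.

Since $f'$ has one zero there, $0\in\{\mu_1,\mu_2\}$. Since $\int_0^LfHf<0$, we have $\mu_1<0$. Thus $\mu_2=0$ is simple, and (i) follows from the Fredholm alternative. Take $E=-\mu_1$. The projection $\Pi$ is a contour integral of resolvents around the first band, and their kernels decay exponentially, uniformly on the contour. ∎

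### 3.2. The acoustic operator

Define
$$g(\phi,\psi)=\rho^{1-p}\partial^\mu\phi\,\partial_\mu\psi,\qquad \mathcal D\phi=\rho^{-p-1}\partial^\mu(\rho^2\partial_\mu\phi),\qquad V=\rho^{-p}\Box\rho.$$
Then $\rho^{-p}\mathcal E(\rho z)=\mathcal Dz+Vz-z^p$. Let
$$X=(\beta-1)\int_0^Z\frac{1-v(a)^2}{(1-av(a))^2}\,da,\qquad X_1=X(1).$$
We regard radial functions as even functions of $X\in[-X_1,X_1]$. We regard $b$ as an odd function of $X$, so that $b'>0$.

In the coordinates $(\sigma,X)$,
$$D:=\frac{\partial_t-v\partial_r}{\sigma_t(1-v^2)}=\partial_\sigma+\frac b\sigma\,\partial_X,\qquad \frac{\partial_r-v\partial_t}{\sigma_t(1-v^2)}=\frac1\sigma\,\partial_X.$$
Consequently, on radial functions,
$$g(\phi,\phi)=-(D\phi)^2+\sigma^{-2}\phi_X^2,\qquad \mathcal D=-D^2+\sigma^{-2}\big(\partial_X^2+\Gamma(X)\partial_X\big),\tag{3.1}$$
where $\Gamma-k/X$ is odd and analytic. Indeed, $g$ determines the principal part of $\mathcal D$. There is no first-order term in $D$ because $\mathcal D\sigma=0$. Homogeneity and parity give the form of the remaining term (cf. [S3, Lemma 2.1]). Likewise, $\sigma^2V$ is an even analytic function of $X$.

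Let $\mathcal H_j$ be the span of the functions $\sigma^{-j}(\log\sigma)^nh(X)$, with $n\ge0$ and $h$ even and real-analytic on $[-X_1,X_1]$. Then
$$D\mathcal H_j\subset\mathcal H_{j+1},\qquad \mathcal D\mathcal H_j\subset\mathcal H_{j+2},\qquad g(\mathcal H_i,\mathcal H_j)\subset\mathcal H_{i+j+2}.$$

**Lemma 8.** *The operator $\mathcal L=\mathcal D-(\ell-1)D^2$ maps $\mathcal H_j$ onto $\mathcal H_{j+2}$.*

*Proof.* We have $\mathcal L(\sigma^\lambda h)=\sigma^{\lambda-2}\mathcal L_\lambda h$, where
$$\mathcal L_\lambda h=(1-\ell b^2)h''+\big[\Gamma-\ell b(b'+2\lambda-1)\big]h'-\ell\lambda(\lambda-1)h.$$
The singular points in $[0,X_1]$ are $0$ and the point $X_s$ where $b=c$. Both are regular singular points.

Let $F$ be even and analytic, and solve $\mathcal L_\lambda h=F$ by power series. For each value of $h(0)$ there is an even analytic solution on $(-X_s,X_s)$, entire in $\lambda$. For each value of $h(X_s)$ there is an analytic solution on $(0,X_1]$. It is meromorphic in $\lambda$, because the second indicial root at $X_s$ is a nonconstant affine function of $\lambda$. Matching the two solutions at $X_s/2$ is a $2\times2$ linear system for $h(0)$ and $h(X_s)$.

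Its determinant is not identically zero. Otherwise, for some large real $\lambda$, there would be an analytic solution of $\mathcal L_\lambda h=0$ on $[0,X_s]$ with $h(0)=1$ and $h'(0)=0$. Then $h''(0)>0$. At a first zero of $h'$ in $(0,X_s)$ the equation would give $h''>0$, which is impossible. So $h(X_s)>0$ and $h'(X_s)\ge0$. For large $\lambda$ this gives $\mathcal L_\lambda h(X_s)<0$, a contradiction.

We obtain a meromorphic family $h_\lambda$ with $\mathcal L(\sigma^\lambda h_\lambda)=\sigma^{\lambda-2}F$. The coefficient of $(\lambda+j)^n$ in the Laurent expansion of $\sigma^\lambda h_\lambda$ at $\lambda=-j$ lies in $\mathcal H_j$. It is mapped to $\sigma^{-j-2}(\log\sigma)^nF/n!$. ∎

### 3.3. The expansion

**Proposition 9.** *For small $T_0$ there are real radial functions $u_a$ and $\theta$, smooth on $\overline{K(T_0)}\setminus\{0\}$, with the following properties. The function $\theta-\sigma$ and all its derivatives in $(\log\sigma,X)$ are $O(\sigma^{-1/2})$, and $u_a=\rho\,(f(\theta)+O(\sigma^{-1}))$. For all multi-indices $\alpha$ and all $n$,*
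$$|\partial^\alpha u_a|\le C_\alpha T^{-\beta(1+|\alpha|)},\qquad |\partial^\alpha\mathcal E(u_a)|\le C_{\alpha,n}T^n.\tag{3.2}$$
*Moreover,*
$$pu_a^{p-1}=(\theta_t^2-\theta_r^2)\,pf(\theta)^{p-1}+O(T^{-2}).\tag{3.3}$$

*Proof.* Take $u_a=\rho\,U(\theta;t,x)$, where $U(s;t,x)$ is antiperiodic in $s$. With primes denoting $\partial_s$, the function $\rho^{-p}\mathcal E(u_a)$ is the value at $s=\theta$ of
$$\mathcal R=g(\theta,\theta)U''+2g(\theta,U')+(\mathcal D\theta)U'+\mathcal DU+VU-U^p.$$
We construct formal series
$$\theta=\sigma+\theta_1+\theta_3+\cdots,\qquad U=f+U_2+U_3+\cdots.$$
Here $\theta_j\in\mathcal H_j$. Each $U_j$ is *of order $j$*, meaning a finite sum of products of elements of $\mathcal H_j$ with smooth antiperiodic functions of parity $(-1)^j$. For any truncation, $\mathcal R$ is a finite sum of terms $R_j$ of order $j$ in this sense. For $\theta=\sigma$ and $U=f$, it is $R_2=Vf$.

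Suppose the terms of order below an even $n\ge2$ vanish. Add $\theta_{n-1}$, $U_n$ and $U_{n+1}$. Lower orders are unaffected, and the terms of orders $n$ and $n+1$ become
$$R_n+2(D\theta_{n-1})f^p+HU_n,\qquad R_{n+1}-2DU_n'+(\mathcal D\theta_{n-1})f'+HU_{n+1}.$$
By Lemma 7(i), the first vanishes for
$$U_n=-H^{-1}R_n+\tfrac2{p-1}(D\theta_{n-1})f.$$
The second is then
$$R_{n+1}+2D(H^{-1}R_n)'+(\mathcal L\theta_{n-1})f'+HU_{n+1}.$$
By Lemma 8, we can choose $\theta_{n-1}$ so that the sum of the first three terms is orthogonal to $f'$. Lemma 7(i) then provides $U_{n+1}$.

By Borel's lemma there are smooth $\theta$ and $U$ with these expansions, differentiable termwise in $s$, $\log\sigma$ and $X$. Since $\sigma\asymp T^{1-\beta}$, this gives all assertions except (3.3).

Finally, $R_2=O(\sigma^{-2})$ contains no logarithm, so
$$U^{p-1}=(1+2D\theta_1)f^{p-1}+O(\sigma^{-2})=-g(\theta,\theta)f^{p-1}+O(\sigma^{-2}).$$
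Multiply by $p\rho^{p-1}$ and use $\rho^{p-1}\sigma^{-2}\asymp T^{-2}$. ∎

## 4. Solving the linearized equation

**Proposition 10.** *There are $T_0\in(0,1)$, $M\ge1$ and a radial, locally Lipschitz function $\omega$ on $K(T_0)$ with*
$$\omega\ge M^{-1}T^{-1/M},\qquad \omega+|\nabla_{t,x}\omega|\le MT^{-M},\tag{4.1}$$
*such that the following holds on each $K=K(T_1)$, $T_1\le T_0$. Let $W$ and $F$ be real, measurable and radial, with $|W-pu_a^{p-1}|\le T^{-2}$, and let $0<\lambda\le1$. If the right side below is finite, then $(\Box-W)\xi=F$ has a real radial distributional solution in $K$ with*
$$\|T^Me^{\lambda\omega}\xi\|_{L^2(K)}\le M\|T^{-M}e^{\lambda\omega}F\|_{L^2(K)}.\tag{4.2}$$

No initial or boundary condition is imposed on $\xi$.

### 4.1. Comoving coordinates

Put $\tau=\log\theta$ and $c_0=b'(0)>0$. For large $\tau_0$, we may use $(\tau,X)\in[\tau_0,\infty)\times[-X_1,X_1]$ as coordinates. Call a function a *symbol* if it is bounded together with all its derivatives in $(\tau,X)$.

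The Minkowski gradient of $\theta$ is parallel to $\partial_\tau+\tilde b\,\partial_X$, where $\tilde b=\theta\,g(\theta,X)/g(\theta,\theta)$. By (3.1), $\theta(\tilde b-b)$ is an odd symbol. Fix $\tau_0$ so large that $\partial_X\tilde b$ has a positive lower bound. Define $y$ by
$$(\partial_\tau+\tilde b\,\partial_X)y=0,\qquad y(\tau_0,X)=X.$$

Backward characteristics stay in the strip and approach $X=0$ at a uniform exponential rate. The function $\Lambda=\log y_X+c_0\tau$ satisfies
$$(\partial_\tau+\tilde b\,\partial_X)\Lambda=c_0-\partial_X\tilde b=O(|X|+e^{-\tau}),$$
so it is bounded. For $n\ge1$, the derivative $\partial_X^n\Lambda$ satisfies a transport equation with damping $n\,\partial_X\tilde b$ and, by induction, a bounded source. The $\tau$-derivatives are bounded by the equation. Hence $\Lambda$ is an even symbol, and $y\asymp X\theta^{-c_0}$ for $X\ge0$.

The coordinates $(\theta,y)$ are orthogonal:
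$$-dt^2+dr^2=a^2(-d\theta^2+m^{-2}dy^2),\qquad a^{-2}=\theta_t^2-\theta_r^2,\qquad m^2=-\frac{g(y,y)}{g(\theta,\theta)}.$$
Here $a\asymp T/\theta$. By (3.1), $\log(\theta^{1+c_0}m)$ is an even symbol.

From now on, derivatives refer to $(\theta,y)$. The operators $\theta\partial_\theta$ and $\theta^{-c_0}\partial_y$ preserve symbols. With $\kappa=k(k-2)/4>0$,
$$a^2r^{k/2}\,\Box\,r^{-k/2}=-m\partial_\theta m^{-1}\partial_\theta+m\partial_ym\partial_y-\kappa a^2r^{-2}.$$
The functions $\theta^2X^2a^2r^{-2}$ and $\theta^2X^2m^2y^{-2}$ are even symbols. They agree at $X=0$, where $r_y=a/m$. Thus $a^2r^{-2}=m^2y^{-2}+O(\theta^{-2})$. Conjugating by $m^{1/2}$ and using (3.3), we obtain
$$a^2m^{-1/2}r^{k/2}(\Box-W)\,r^{-k/2}m^{1/2}=P+Q,\qquad P=H+\partial_ym^2\partial_y-\frac{\kappa m^2}{y^2}.\tag{4.3}$$
Here $H$ acts in $\theta$, and $Q$ is a function with $|Q|\lesssim\theta^{-2}$. The essential point is that $H$ does not depend on $y$.

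### 4.2. The weight

Fix a smooth function $\eta$ on $[0,\infty)$ with $\eta>0$, $\eta'>0$, and $\eta(s)=s$ for $s\ge1$. Put
$$y_*=\theta^{-c_0-3/4},\qquad Y=y_*\,\eta(y/y_*),\qquad q=\frac mY,\qquad \omega=Y^{-1/(20(c_0+1))}.$$
Then $Y\asymp y+y_*$ and $y_*\lesssim Y\lesssim\theta^{-c_0}$. In particular (4.1) holds for large $M$. Also
$$\theta^{-1}\lesssim q\lesssim\theta^{-1/4},\qquad |m_y|\lesssim m/Y.$$
For a large constant $N_0$, set
$$\varphi=N_0\log Y-\lambda\omega,\qquad N=N_0+\lambda\omega.$$
Then $\varphi_y\asymp N/Y$ and $|\varphi_{yy}|\lesssim N/Y^2$.

Implicit constants below do not depend on $N_0$, $\lambda$, $T_0$ or $W$. We first choose $N_0$ large and $\varepsilon>0$ small, and then $T_0$ small. Since $\omega\lesssim\theta^{1/20}$, we may assume $N\le\theta^{1/10}$.

The derivatives $\varphi_\theta=O(N/\theta)$ and $\varphi_{\theta\theta}=O(N/\theta^2)$ are supported in $y\le y_*$, where $q\asymp\theta^{-1/4}$. So, for small $T_0$,
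$$Nq\le\varepsilon,\qquad |\varphi_\theta|\le\varepsilon q^2,\qquad \varphi_\theta^2+|\varphi_{\theta\theta}|+|Q|\lesssim q^2.\tag{4.4}$$

### 4.3. The Carleman estimate

Let $\Phi\in C_c^\infty(K)$ be real and radial. Put
$$\phi=m^{-1/2}r^{k/2}\Phi,\qquad \psi=e^\varphi\phi,\qquad F_0=e^\varphi(P+Q)\phi.$$
Let $\Omega$ be the image of $K$ in the $(\theta,y)$ half-plane, and extend these functions by zero outside it. Norms are in $L^2(\Omega,d\theta\,dy)$. We claim that
$$\|q\psi\|\lesssim\|q^{-1}F_0\|.\tag{4.5}$$

The function $\psi$ is $y^{k/2}$ times a smooth function, and $k\ge3$. So no boundary terms arise at $y=0$ below. Since $m\asymp\theta^{-1-c_0}$, Hardy's inequality gives
$$\|m\psi/y\|\lesssim\|m\psi_y\|.\tag{4.6}$$
By (4.4),
$$P\psi+m^2\varphi_y^2\psi-2m^2\varphi_y\psi_y=F_1,\qquad |F_1-F_0|\lesssim Nq^2|\psi|+\varepsilon q^2|\psi_\theta|.\tag{4.7}$$
Define
$$A=\|N^{1/2}m\psi_y\|,\qquad B=\|Nq\psi\|,\qquad S=\|q^{-1}F_0\|+B+\varepsilon\|q\psi_\theta\|.$$
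Then $\|q^{-1}F_1\|\lesssim S$.

**Step 1: $A\lesssim S$.** The function $\tilde\psi=Y^{1/2}\psi$ satisfies the equation in (4.7) with $\tilde\varphi=\varphi+\frac12\log Y$ in place of $\varphi$. The right side is $Y^{1/2}\tilde F_1$, with $\|q^{-1}\tilde F_1\|\lesssim S$.

Multiply this equation by $-\tilde\psi_y$ and integrate. The term containing $H$ vanishes, because $H$ is symmetric and independent of $y$. We get
$$\int(2m^2\tilde\varphi_y-mm_y)\tilde\psi_y^2+\frac12\int\partial_y\Big(m^2\tilde\varphi_y^2-\frac{\kappa m^2}{y^2}\Big)\tilde\psi^2=-\int Y^{1/2}\tilde F_1\tilde\psi_y.$$
For large $N_0$, the first coefficient is $\gtrsim Nm^2/Y$. Moreover,
$$|\partial_y(m^2\tilde\varphi_y^2)|\lesssim \frac{N^2q^2}{Y},\qquad -\partial_y\frac{m^2}{y^2}\ge\frac{m^2}{y^2}\Big(\frac2y-\frac CY\Big)\ge-C'\frac{q^2}{Y}.$$
Thus $\tilde A=\|N^{1/2}mY^{-1/2}\tilde\psi_y\|$ satisfies $\tilde A^2\lesssim B^2+S\tilde A$. Hence $A\lesssim\tilde A+B\lesssim S$.

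**Step 2: $S\lesssim\|q^{-1}F_0\|+B$.** Multiply (4.7) by $q^2\psi$ and integrate by parts. Using $q\le1$, $|q_\theta|\lesssim q$, $|q_y|\lesssim q/Y$ and (4.6), we find
$$\|q\psi_\theta\|^2\lesssim B\|q\psi_\theta\|+A^2+B^2+SB.$$
So $\|q\psi_\theta\|\lesssim S$. For small $\varepsilon$, the last term in the definition of $S$ can be absorbed.

**Step 3: $B^2\lesssim N_0^{-1/2}S^2$.** Let $J=1-2\Pi$, acting in $\theta\in\mathbb R$. It commutes with $\partial_y$ and with multiplication by $y^{-1}$. Each weight $w\in\{m,\,q,\,N^{1/2}q\}$ satisfies
$$w(\theta,y)\lesssim(1+|\theta-\theta'|)^C\,w(\theta',y)\quad\text{on }\Omega.$$
By Lemma 7(ii) and Schur's test, $\|wJz\|\lesssim\|wz\|$ for $z$ supported in $\Omega$.

Multiply (4.7) by $J\psi$ and integrate. The spectral gap and (4.4) give
$$\int H\psi\,J\psi\ge E\|\Pi\psi\|^2,\qquad \int m^2\varphi_y^2\psi\,J\psi\ge C^{-1}B^2-C\varepsilon B\|\Pi\psi\|.$$
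For small $\varepsilon$, the sum of these two terms is $\gtrsim B^2$. The remaining terms satisfy
$$\Big|\int m^2\psi_y\,J\psi_y\Big|+\Big|\int\frac{m^2}{y^2}\psi\,J\psi\Big|\lesssim\|m\psi_y\|^2\le N_0^{-1}A^2,$$
$$\Big|\int m^2\varphi_y\psi_y\,J\psi\Big|\lesssim A\|N^{1/2}q\psi\|\le N_0^{-1/2}AB,$$
$$\Big|\int F_1\,J\psi\Big|\lesssim S\|q\psi\|\le N_0^{-1}SB.$$
Together with Step 1, this proves Step 3.

For large $N_0$, Steps 2 and 3 give $B\lesssim\|q^{-1}F_0\|$. This proves (4.5).

*Proof of Proposition 10.* With $N_0$ now fixed, the quantities $a$, $m$, $q$, $Y^{N_0}$ and the Jacobian of $(t,r)\mapsto(\theta,y)$ are bounded above and below by constant multiples of powers of $T$. So (4.3) and (4.5) imply, for large $M$,
$$\|T^Me^{-\lambda\omega}\Phi\|_{L^2(K)}\le M\|T^{-M}e^{-\lambda\omega}(\Box-W)\Phi\|_{L^2(K)}.$$
Hence the functional $T^{-M}e^{-\lambda\omega}(\Box-W)\Phi\mapsto\int F\Phi$ is well defined and bounded on a subspace of radial $L^2(K)$. The Riesz representation theorem gives a radial $\xi$ satisfying (4.2) and
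$$\int\xi\,(\Box-W)\Phi=\int F\Phi$$
for all radial test functions $\Phi$. Averaging over rotations extends this identity to all test functions. ∎

## 5. Proof of Theorem 3

We correct $u_a$ by a Newton iteration with smoothing.

### 5.1. The scheme

Put $C_0=3(d+1)$ and
$$\lambda_j=2^{-j},\qquad \delta_j=4^{-Mj},\qquad h_j=2^{-\gamma j}.$$
Fix $\gamma$ so large that $2^\gamma\ge8C_0$ and $h_j^{1/2}\le\delta_j^{2M+2p\beta}$. We start at a large index $j_0$. All constants are independent of $j$ and $j_0$ until $j_0$ is fixed. Set
$$T_{j_0}=2^{-j_0/M},\qquad T_{j+1}=T_j-h_j,\qquad K_j=K(T_j),\qquad T_*=\lim T_j>0.$$

Let $\chi:\mathbb R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Put
$$\chi_j=\chi(T/\delta_j),\qquad G_j=\chi(2^{j/M}T)\,\mathcal E(u_a).$$
Let $\varrho\in C_c^\infty(K(1))$ be nonnegative and radial in $x$, with integral $1$. For $z=(t,x)$, define
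$$S_jF(z)=\int\varrho(z')F(z+h_jz')\,dz'.$$
By convexity of the cone, $S_j$ maps $L^2_{\rm loc}(K_j)$ to functions smooth on $\overline{K_{j+1}}$. It commutes with derivatives and preserves radial symmetry. By (4.1), for $j\ge j_0$, the weight $\omega$ varies by at most $1$ along the segments involved when $T\ge\delta_j$.

We construct real radial $u_j$ and $F_j$, smooth on $\overline{K_j}\setminus\{0\}$, such that
$$\mathcal E(u_j)=F_j+\mathcal E(u_a)-G_j,\qquad F_j=0\ \text{ for }T\le\delta_{j-1}.\tag{5.1}$$
Start with $u_{j_0}=u_a$ and $F_{j_0}=0$. Given $u_j$, put $W_j=pu_j^{p-1}$. Solve $(\Box-W_j)\xi_j=-F_j$ in $K_j$ by Proposition 10 with $\lambda=\lambda_j$; its hypothesis is checked below. Set
$$\zeta_j=\chi_jS_j\xi_j,\qquad u_{j+1}=u_j+\zeta_j.$$
Since $\chi_jS_jF_j=S_jF_j$, (5.1) holds at step $j+1$ with
$$F_{j+1}=(1-S_j)F_j+\chi_j[S_j,W_j]\xi_j+[\Box,\chi_j]S_j\xi_j-\sum_{i=2}^p\binom pi u_j^{p-i}\zeta_j^i+(G_{j+1}-G_j).\tag{5.2}$$

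### 5.2. Estimates

Define
$$e_{j,i}=h_j^i\max_{|\alpha|=i}\|e^{\lambda_j\omega}\partial^\alpha F_j\|_{L^2(K_j)},\qquad e_j=e_{j,0}.$$
Assume inductively that
$$e_{j'}\le h_{j'}^{d+3}\qquad(j_0\le j'\le j).\tag{5.3}$$
At every step at which $\xi_j$ has been constructed, (4.2) gives
$$\|e^{\lambda_j\omega}\xi_j\|_{L^2(K_j\cap\{T\ge\delta_j\})}\le M\delta_j^{-2M}e_j.$$
The inequalities of Young and Cauchy–Schwarz then give
$$\|e^{\lambda_j\omega}\partial^\alpha\zeta_j\|_{L^2}\le C_\alpha h_j^{-|\alpha|}\delta_j^{-2M}e_j,\qquad \|\partial^\alpha\zeta_j\|_{L^\infty}\le C_\alpha h_j^{-|\alpha|-d}e_j\le C_\alpha h_j^{3-|\alpha|}.\tag{5.4}$$

Each earlier correction $\zeta_{j'}$ vanishes for $T\le\delta_{j'}$, so $|u_j-u_a|\le CT^{2\beta}$. Also $|u_a|^{p-2}\le CT^{-2\beta}$. Therefore $|W_j-pu_a^{p-1}|\le C\le T^{-2}$ for large $j_0$, and Proposition 10 does apply at step $j$. From (3.2) and (5.4) we also get
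$$|\partial^\alpha u_j|\le C_\alpha\,\delta_j^{-2\beta}\,h_j^{-\max(|\alpha|-1,\,0)}\qquad(T\ge\delta_j).\tag{5.5}$$

We now bound the contribution of each term of (5.2) to $e_{j+1,i}$.

1. By the triangle inequality and by the fundamental theorem of calculus, the first term contributes at most $C_02^{-\gamma i}\min(e_{j,i},e_{j,i+1})$.

2. The commutator has kernel $h_j^{-d-1}\varrho((z'-z)/h_j)\,(W_j(z')-W_j(z))$. By (5.5), its $z$-derivatives of order $i$ are bounded by $C_i\delta_j^{-2p\beta}h_j^{1-i}h_j^{-d-1}$. So it contributes at most $C_ih_j\delta_j^{-2p\beta-2M}e_j\le C_ih_j^{1/2}e_j$.

3. The third term is supported in $\delta_j\le T\le2\delta_j$. There (4.1) gives $e^{(\lambda_{j+1}-\lambda_j)\omega}\le\exp(-2^j/(4M))$. So it contributes at most $C_ih_j^{1/2}e_j$.

4. In the fourth term, place one factor $\zeta_j$ in weighted $L^2$ and all other factors in $L^\infty$. By (5.4) and (5.5), it contributes at most $C_ih_j^{1/2}e_j$.

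5. The last term is supported where $T\asymp2^{-j/M}$ and $\lambda_j\omega\le2M$. By (3.2), it contributes at most $C_{i,n}h_j^n$ for every $n$.

Fix $n\ge1$ and put $E_j=\sum_{i=0}^n2^{\gamma ni}e_{j,i}$. In item 1, use $e_{j,i+1}$ when $i<n$, and $e_{j,n}$ when $i=n$. This yields
$$E_{j+1}\le\big(2C_02^{-\gamma n}+C_nh_j^{1/2}\big)E_j+C_nh_j^n.$$
Since $2^\gamma\ge8C_0$, there is $j(n)$, independent of $j_0$, such that
$$\frac{E_{j+1}}{h_{j+1}^{n-1}}\le\frac12\,\frac{E_j}{h_j^{n-1}}+\frac12\qquad\big(j\ge\max\{j_0,j(n)\}\big).\tag{5.6}$$

### 5.3. Conclusion

First take $n=d+4$, and fix $j_0\ge j(n)$ large enough for the requirements above. Since $E_{j_0}=0$, (5.6) gives $E_{j+1}\le h_{j+1}^{d+3}$. This closes the induction (5.3), so the iteration continues indefinitely.

With $j_0$ fixed, (5.6) for arbitrary $n$ shows that $e_j=O(h_j^{n-1})$ for every $n$. By (5.4), the series $\sum\zeta_j$ converges with all derivatives on $\overline{K(T_*)}$. Since $\zeta_j$ vanishes for $T\le\delta_j$, the sum is $O(T^n)$ for every $n$.

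Put $u=u_a+\sum\zeta_j$. In (5.1), $F_j\to0$ in $L^2$ and $G_j\to\mathcal E(u_a)$ locally uniformly. Hence $\mathcal E(u)=0$. By Proposition 9,
$$u=\rho\,\big(f(\sigma)+O(\sigma^{-1/2})\big).$$
This proves Theorem 3, and with it Theorem 1. ∎
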